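\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\newcommand{\T}{\mathbb T}
\newcommand{\C}{\mathbb C}
\newcommand{\h}{\mathcal H}
\newcommand{\B}{\mathcal B}
\newcommand{\M}{\mathcal M}
\newcommand{\m}{\boldsymbol m}
\newcommand{\bS}{\boldsymbol S}
\newcommand{\e}{\varepsilon}
\newcommand{\f}{\varphi}
\newcommand{\om}{\omega}
\newcommand{\tr}{\operatorname{trace}}
\newcommand{\const}{\operatorname{const}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title{Operator-valued maps on the disc algebra\\ and their extensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a bounded linear map from the disc algebra to $\B(\h)$ need not have a bounded extension to $C(\T)$. Such a map can have matrix norms that grow arbitrarily slowly. For maps into $n\times n$ matrices the best extension constant is $(\log n)^{1+o(1)}$, so the exponent in Bourgain's upper bound cannot be lowered. We also describe the von Neumann algebras for which an extension always exists.
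\end{abstract}

\maketitle

\section{\bf Introduction}

Let $C_A$ be the disc algebra, regarded as a subspace of $C(\T)$, and let $u$ be a bounded linear map from $C_A$ to the algebra $\B(\h)$ of bounded operators on a Hilbert space. By the Hahn--Banach theorem, there are measures $\mu_{x,y}$ on $\T$ such that
$$
(u(f)x,y)=\int f\,d\mu_{x,y},\qquad \|\mu_{x,y}\|\le\const\|x\|\,\|y\|,\qquad x,y\in\h.
$$
We are concerned with the question whether these measures can be chosen to depend sesquilinearly on $x$ and $y$. Equivalently, {\it does $u$ extend to a bounded linear map from $C(\T)$ to $\B(\h)$?} The fact that $C_A$ is uncomplemented in $C(\T)$ does not decide this, because the extension may take any values in $\B(\h)$.

Two classical theorems give extensions under additional assumptions. The first is due to Bourgain \cite{B} (see also \cite{K}). He proved that every bounded operator from $C_A$ to a Banach space of finite cotype extends to $C(\T)$. This applies to the Schatten classes $\bS_p$, $1\le p<\infty$. He also proved that an operator $u$ of rank $r\ge2$ from $C_A$ to any Banach space has an extension of norm at most $\const\,(\log r)\|u\|$. The space $\B(\h)$ has no finite cotype when $\dim\h=\infty$. However, neither has its commutative analogue $\ell^\infty$, and operators into $\ell^\infty$ always extend.

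The second is the Arveson--Wittstock theorem (see \cite{Pa}). Let $M_k$ be the algebra of $k\times k$ matrices with the operator norm. Denote by $\|u\|_k$ the norm of the map obtained by applying $u$ entrywise to $M_k$-valued functions. If $\|u\|_{\rm cb}=\sup_k\|u\|_k$ is finite, then $u$ extends to $C(\T)$.

Bounded maps on $C_A$ need not be completely bounded. Pisier \cite{Pi1} solved the Halmos problem by showing that this happens even for homomorphisms. His homomorphism, though, does have a bounded linear extension to $C(\T)$; see the last remark of \S 5. To our knowledge, the question above has remained open.

We answer it in the negative. Moreover, we show that no condition on the rate of growth of $\|u\|_k$, short of boundedness, guarantees a bounded extension.

We also estimate the size of the obstruction. Let $\lambda(n,k)$ be the least constant such that every bounded $u:C_A\to M_n$ has an extension $\tilde u:C(\T)\to M_n$ with $\|\tilde u\|\le\lambda(n,k)\|u\|_k$. Bourgain's theorem gives
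\begin{equation}\label{up}
\lambda(n,k)\le\const\,\log n,\qquad n\ge2.
\end{equation}
In \S 4 we prove that
$$
\lambda(n,1)=(\log n)^{1+o(1)},\qquad n\to\infty,
$$
and that the same holds for $\lambda(n,k)$ if $k\le n^\alpha$ with a fixed $\alpha<1/2$.

The idea is as follows. Operators from $C_A$ to $\ell^\infty$ extend, and so do operators from $C_A$ to Hilbert space. But an operator that is bounded for both norms need not have one extension that is good for both. The intersection of the two norms can be realized on a well complemented subspace of $M_n$.

The polynomials that give such an operator are constructed in \S 2, and the complemented subspace in \S 3. In \S 5 we treat infinite-dimensional spaces and give applications to von Neumann algebras and to projective tensor products.

\section{\bf Two lacunary polynomials}

Let $\m$ be normalized Lebesgue measure on $\T$. Given an integer $q\ge6$, we put
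\begin{equation}\label{par}
P=2^{q^2},\qquad \e=(6q)^{-q},\qquad d=q2^qP,\qquad N=4^{d+1}.
\end{equation}
Note that $\e P=(2^q/6q)^q\ge6$. The sums $\sum_{j=1}^d\eta_j4^j$ with $\eta_j\in\{-1,0,1\}$ are pairwise distinct and have modulus less than $N$. We denote by $\Lambda$ the set of sums of $q$ distinct numbers $4^j$, $1\le j\le d$.

\begin{lem}\label{phi}
There is a trigonometric polynomial $\f$ of degree less than $N$ such that $\|\f\|_{L^1}\le1$,
$$
\hat\f(-n)=\e\quad\text{for }n\in\Lambda,\qquad\text{and}\qquad
|\hat\f(n)|\le P^{-1}\quad\text{for }n\ge0.
$$
\end{lem}

\begin{lem}\label{hh}
There is a polynomial $h$ with spectrum in $\Lambda$ and nonnegative coefficients such that $\sum_n\hat h(n)=P$ and
\begin{equation}\label{pal}
\Big|\sum_{n\in\Lambda}\hat h(n)\hat\mu(-n)\Big|\le3\|\mu\|
\end{equation}
for every complex measure $\mu$ on $\T$ with $\hat\mu(n)=0$ for all $n\ge0$.
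\end{lem}

The first lemma uses the method of averaging Riesz products due to Drury \cite{D} and M\'ela \cite{M}. Measures whose Fourier coefficients are small on one side were studied by de Leeuw and Katznelson \cite{LK}. The second lemma is an inequality of the Paley--Fefferman type (cf.\ \cite{SS}), and we prove it by Paley's factorization argument.

\medskip

{\bf Proof of Lemma \ref{phi}.} Let $p$ be a polynomial of degree at most $q^2$ with $|p|\le1$ on $[-\frac12,\frac12]$. The maximum principle, applied to $w^{-q^2}p\big((w+w^{-1})/4\big)$ for $|w|\ge1$, gives Bernstein's estimate
$$
|p(z)|\le\Big(2|z|+\sqrt{1+4|z|^2}\Big)^{q^2}\le e^{2q^2|z|},\qquad z\in\C.
$$
By Cauchy's inequality on the circle $|z|=1/(2q)$, the coefficient of $z^q$ in $p$ has modulus at most $(2eq)^q\le\e^{-1}$. By the Hahn--Banach theorem, there is a measure $\sigma$ on $[-\frac12,\frac12]$ with $\|\sigma\|\le1$ whose moments $\sigma_l=\int t^l\,d\sigma(t)$ satisfy $\sigma_q=\e$ and $\sigma_l=0$ for $q<l\le q^2$. Since $|\sigma_l|\le2^{-l}$ for all $l$, we have
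\begin{equation}\label{mom}
|\sigma_l|\le P^{-1},\qquad l>q.
\end{equation}

For $t\in[-\frac12,\frac12]$ and $\zeta\in\T$, the Riesz product
$$
R_{t,\zeta}(z)=\prod_{j=1}^d\big(1+t\zeta z^{4^j}+t\bar\zeta\bar z^{4^j}\big)
$$
is nonnegative on $\T$ and has integral 1. Put
$$
\f=\iint\zeta^qR_{t,\zeta}\,d\m(\zeta)\,d\sigma(t).
$$
Then $\|\f\|_{L^1}\le1$. The spectrum of $\f$ is contained in the set of numbers $n=\sum\eta_j4^j$ with $\sum\eta_j=-q$. For such $n$ we have $\hat\f(n)=\sigma_l$, where $l=\sum|\eta_j|\ge q$. The equality $l=q$ holds exactly when $-n\in\Lambda$. The result now follows from \eqref{mom}. $\blacksquare$

\medskip

{\bf Proof of Lemma \ref{hh}.} Divide $\{1,\dots,d\}$ into $P$ consecutive blocks of length $q2^q$. Divide the $b$th block into $q$ sets $E_{b,1},\dots,E_{b,q}$ of $2^q$ elements each, and put
$$
h_b(z)=\prod_{i=1}^q\Big(2^{-q}\sum_{j\in E_{b,i}}z^{4^j}\Big),\qquad h=\sum_{b=1}^Ph_b.
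$$
Each $h_b$ has exactly $P$ nonzero coefficients, all equal to $P^{-1}$, and its spectrum lies in $\Lambda$. Thus
$$
\sum_n\hat h(n)=P,\qquad\|h_b\|_{L^\infty}=1,\qquad\sum_{b=1}^P\|h_b\|_{L^2}^2=1.
$$
Let $a_b=4^{(b-1)q2^q+1}$. The spectrum of $h_b$ consists of positive multiples of $a_b$ that are less than $a_{b+1}/2$.

By the F.\ and M.\ Riesz theorem, $\bar\mu=F\m$ with $F\in H^1$, and the left-hand side of \eqref{pal} equals $|\int F\bar h\,d\m|$. We may assume that $\|F\|_{L^1}=1$. Then $F=fg$ with $f$ and $g$ unit vectors in $H^2$. Let $f_b$ be the part of the Fourier series of $f$ with frequencies in $[a_b/2,a_{b+1}/2)$, and let $f_{<b}$ be the part with frequencies in $[0,a_b/2)$. Define $g_b$ and $g_{<b}$ in the same way.

Frequencies of $f$ or $g$ that are at least $a_{b+1}/2$ do not contribute to $\int fg\bar h_b\,d\m$. Neither does $f_{<b}g_{<b}$, whose degree is less than $a_b$. Hence
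$$
\int F\bar h_b\,d\m=\int\big(f_bg_b+f_{<b}g_b+f_bg_{<b}\big)\bar h_b\,d\m.
$$
The differences $i-n$, where $0\le i<a_b/2$ and $n$ is a multiple of $a_b$, are pairwise distinct. Therefore
$$
\|f_{<b}\bar h_b\|_{L^2}=\|f_{<b}\|_{L^2}\|h_b\|_{L^2}\le\|h_b\|_{L^2},
$$
and similarly for $g$. It follows that
$$
\Big|\int F\bar h\,d\m\Big|\le\sum_{b=1}^P\Big(\|f_b\|_{L^2}\|g_b\|_{L^2}
+\|h_b\|_{L^2}\|g_b\|_{L^2}+\|f_b\|_{L^2}\|h_b\|_{L^2}\Big)\le3
$$
by the Cauchy--Schwarz inequality. $\blacksquare$

\section{\bf Rosenthal spaces in matrix algebras}

Let $\Omega$ be a set of $N\ge4$ points, and let $s$ be an integer with $1\le s\le N$. For a function $y:\Omega\to M_k$ we put
$$
\|y\|_{(s)}=\max\bigg\{\max_{\om\in\Omega}\|y(\om)\|,\
\Big\|\frac1s\sum_{\om\in\Omega}y(\om)y(\om)^*\Big\|^{1/2}\bigg\}.
$$
This is a norm. We denote by $X$ the space of scalar functions on $\Omega$ with this norm. It is the case $p=\infty$ of the spaces introduced by Rosenthal \cite{R}.

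\begin{thm}\label{ros}
Let $k\ge1$ and $n=4k^2N^2$. There are matrices $G_\om\in M_n$, $\om\in\Omega$, and a linear map $Q:M_n\to X$ such that
\begin{equation}\label{emb}
\Big\|\sum_{\om\in\Omega}y(\om)\otimes G_\om\Big\|\le6\|y\|_{(s)}
\quad\text{for all}\quad y:\Omega\to M_k,
\end{equation}
$\|Q\|\le\sqrt2$, and $Q\big(\sum_\om y(\om)G_\om\big)=y$ for all $y\in X$.
\end{thm}

This is a matrix counterpart of the Khintchine and Rosenthal inequalities for free random variables and of the accompanying complementation results; see \cite{HP} and \cite{JPX}. We use the following result, which is the case $c=1$ of Theorem 3.3 of \cite{HT}. The way we combine it with a net argument follows \cite{Pi2}.

\medskip

{\bf The Haagerup--Thorbj{\o}rnsen inequality.} {\em Let $\{g_\iota\}$ be a finite family of random $r\times r$ matrices all of whose entries are independent centered complex Gaussian variables of variance $1/r$. Let $a_\iota$ be operators from one Hilbert space to another such that $\|\sum a_\iota^*a_\iota\|\le1$ and $\|\sum a_\iota a_\iota^*\|\le1$. Then $S=\sum a_\iota\otimes g_\iota$ satisfies}
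$$
\mathbb E\exp(tS^*S)\le\exp\big(4t+4t^2/r\big)I,\qquad0\le t\le r/2.
$$

\medskip

{\bf Proof of Theorem \ref{ros}.} Put $r=4k^2N$, so that $r\ge16$ and $n=Nr$. Take Gaussian matrices $g_{i\om}$, $1\le i\le s$, $\om\in\Omega$, as above. Let $e_{i\om}$ be the $s\times N$ matrix units, and put
$$
G_\om=s^{-1/2}\sum_{i=1}^se_{i\om}\otimes g_{i\om}.
$$
These are $sr\times n$ matrices. It suffices to work with matrices of this shape: we identify them with elements of $M_n$ by adding zero rows, and deleting those rows is a contraction.

Suppose that $y:\Omega\to M_k$ and $\|y\|_{(s)}\le1$. Then
$$
S_y=\sum_\om y(\om)\otimes G_\om=\sum_{i,\om}a_{i\om}\otimes g_{i\om},
\qquad a_{i\om}=s^{-1/2}y(\om)\otimes e_{i\om}.
$$
We have
$$
\sum_{i,\om}a_{i\om}^*a_{i\om}=\bigoplus_\om y(\om)^*y(\om),\qquad
\sum_{i,\om}a_{i\om}a_{i\om}^*=\Big(\frac1s\sum_\om y(\om)y(\om)^*\Big)\otimes I_s,
$$
and both operators are contractions. The matrix $S_y^*S_y$ has size $kNr$. The Haagerup--Thorbj{\o}rnsen inequality with $t=r/2$ gives
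$$
\mathbb P\{\|S_y\|>3\}\le e^{-9r/2}\,\mathbb E\tr\exp\big(\tfrac r2S_y^*S_y\big)\le kNr\,e^{-3r/2}.
$$

The space of functions $y:\Omega\to M_k$ has real dimension $r/2$. So its unit ball contains a $\frac12$-net of at most $5^{r/2}\le e^r$ points. The probability that $\|S_y\|>3$ at some point of the net is at most $\frac14r^2e^{-r/2}<\frac14$. Outside this event, the norm $\gamma$ of the map $y\mapsto S_y$ satisfies $\gamma\le3+\gamma/2$, which gives \eqref{emb}.

Next, $sr\|G_\om\|_{\bS_2}^2$ is a sum of $sr^2$ independent exponential variables of mean 1. Thus $\|G_\om\|_{\bS_2}^2$ has mean $r$ and variance $1/s$. By Chebyshev's inequality,
\begin{equation}\label{hs}
\|G_\om\|_{\bS_2}^2\ge r/2\quad\text{for all}\quad\om\in\Omega
\end{equation}
outside an event of probability at most $4N/r^2<\frac14$. We fix matrices for which both \eqref{emb} and \eqref{hs} hold.

The matrices $G_\om$ occupy disjoint sets of $r$ columns. Hence they have rank at most $r$ and are pairwise orthogonal in $\bS_2$. For an $sr\times n$ matrix $T$, put
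$$
(QT)(\om)=\frac{\tr(G_\om^*T)}{\|G_\om\|_{\bS_2}^2}.
$$
By orthogonality, $Q(\sum y(\om)G_\om)=y$. Since $\|G_\om\|_{\bS_1}\le\sqrt r\,\|G_\om\|_{\bS_2}$, it follows from \eqref{hs} that $|(QT)(\om)|\le\sqrt2\,\|T\|$. Finally, by \eqref{hs} and Bessel's inequality,
$$
\frac r2\sum_\om|(QT)(\om)|^2\le\|T\|_{\bS_2}^2\le sr\|T\|^2.
$$
Thus $\|QT\|_{(s)}\le\sqrt2\,\|T\|$. $\blacksquare$

\section{\bf The case of matrices}

The main result of this section is the following lower bound for the constants $\lambda(n,k)$ defined in \S 1.

\begin{thm}\label{asy}
There is an absolute constant $c$ such that, whenever $x=\log_2(n/k^2)\ge c$,
$$
\lambda(n,k)\ge x\exp\big(-c\sqrt{\log x}\,\log\log x\big).
$$
In particular, for each $\alpha\in[0,1/2)$ we have $\lambda(n,k)=(\log n)^{1+o(1)}$ as $n\to\infty$, uniformly in $1\le k\le n^\alpha$.
\end{thm}

We deduce it from a more explicit statement.

\begin{thm}\label{fin}
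Let $q\ge6$ and $k\ge1$. Define $P$, $\e$, and $N$ by \eqref{par}, and let $n=4k^2N^2$. Then there is a linear map $u:C_A\to M_n$ with
$$
\|u\|_k\le1\qquad\text{and}\qquad\|u\|_{\rm cb}\le N
$$
such that every linear extension $\tilde u:C(\T)\to M_n$ of $u$ satisfies
$$
\|\tilde u\|\ge\frac{\e P}{68}=\frac1{68}\Big(\frac{2^q}{6q}\Big)^q.
$$
\end{thm}

Let $\Omega$ be the group of $N$th roots of unity and let $s=N/P^2$, which is a positive integer. Let $X$ be the corresponding space from \S 3, and let $\f$ be the polynomial from Lemma \ref{phi}. For a scalar or matrix function $f$ with entries in $C_A$, put
$$
(vf)(\om)=(\f*f)(\om),\qquad\om\in\Omega.
$$

\begin{lem}\label{vv}
We have $\|vf\|_{(s)}\le\|f\|_{L^\infty}$ for all such $f$. Every linear map $w:C(\T)\to X$ that coincides with $v$ on $C_A$ has norm at least $\e P/8$.
\end{lem}

{\bf Proof.} Let $y=vf$. Since $\|\f\|_{L^1}\le1$, we have $\|y(\om)\|\le\|f\|_{L^\infty}$. The spectrum of $\f*f$ lies in $[0,N)$. By Parseval's identity on $\Omega$ and on $\T$,
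$$
\frac1s\sum_\om y(\om)y(\om)^*=P^2\sum_{j=0}^{N-1}|\hat\f(j)|^2\hat f(j)\hat f(j)^*
\le\int ff^*\,d\m\le\|f\|_{L^\infty}^2I.
$$
This proves the first assertion.

Now let $w$ be a bounded extension of $v$. For $f\in C(\T)$, put $f_\om(z)=f(\bar\om z)$. The functional
$$
f\mapsto\frac1N\sum_{\om\in\Omega}(wf_\om)(\om)
$$
has norm at most $\|w\|$. Hence there is a measure $\nu$ on $\T$ with $\|\nu\|\le\|w\|$ and
$$
\hat\nu(j)=\frac1N\sum_{\om\in\Omega}\bar\om^j\,(wz^j)(\om),\qquad j\in\mathbb Z.
$$
If $j\ge0$, then $(wz^j)(\om)=\hat\f(j)\om^j$, and so $\hat\nu(j)=\hat\f(j)$. For every integer $j$, the Euclidean part of the norm of $X$ gives
$$
|\hat\nu(j)|\le\Big(\frac1N\sum_\om|(wz^j)(\om)|^2\Big)^{1/2}
\le\Big(\frac sN\Big)^{1/2}\|w\|=\frac{\|w\|}P.
$$
We can apply Lemma \ref{hh} to $\mu=\f\m-\nu$. Since $\hat\f(-j)=\e$ for $j\in\Lambda$, we obtain
$$
\e P-\|w\|\le\Big|\sum_{j\in\Lambda}\hat h(j)\big(\hat\f(-j)-\hat\nu(-j)\big)\Big|\le3(1+\|w\|).
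$$
Thus $\|w\|\ge(\e P-3)/4\ge\e P/8$. $\blacksquare$

\medskip

{\bf Proof of Theorem \ref{fin}.} Take $G_\om$ and $Q$ from Theorem \ref{ros}, and put
$$
u(f)=\frac16\sum_{\om\in\Omega}(\f*f)(\om)\,G_\om,\qquad f\in C_A.
$$
By \eqref{emb} and Lemma \ref{vv}, $\|u\|_k\le1$.

Applying \eqref{emb} to a function supported at one point, we get $\|G_\om\|\le6$. Thus $u$ is a sum of $N$ maps, each of which is a functional of norm at most 1 multiplied by a contraction. Hence $\|u\|_{\rm cb}\le N$.

If $\tilde u$ extends $u$, then $6Q\tilde u$ extends $v$. By Lemma \ref{vv}, $6\sqrt2\,\|\tilde u\|\ge\e P/8$. It remains to note that $48\sqrt2<68$. $\blacksquare$

\medskip

{\bf Proof of Theorem \ref{asy}.} The matrices in Theorem \ref{fin} have size $k^22^{x_q}$, where $x_q=4q2^{q^2+q}+6$. If $x\ge x_6$, choose $q\ge6$ such that $x_q\le x<x_{q+1}$. Compression to a corner is a contraction, so $\lambda(n,k)$ is nondecreasing in $n$. Therefore
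$$
\lambda(n,k)\ge\frac1{68}\,2^{q^2}(6q)^{-q}\ge x_{q+1}\exp(-\const\,q\log q).
$$
Since $x_{q+1}>x$ and $q^2\le\log_2x$, this proves the first assertion. The second follows from the first and \eqref{up}. $\blacksquare$

\medskip

{\bf Remark.} If $n\le2^p$, the operator norm and the $\bS_p$ norm on $M_n$ differ by a factor of at most 2. Hence the constant in Bourgain's extension theorem for maps into $\bS_p$ is at least $p^{1-o(1)}$ as $p\to\infty$.

\section{\bf The infinite-dimensional case}

In this section $\h$ is a separable infinite-dimensional Hilbert space. The following theorem answers the question of \S 1.

\begin{thm}\label{main}
Let $\{\rho_k\}_{k\ge1}$ be any sequence such that $\rho_k\ge1$ and $\rho_k\to\infty$. Then there is a compact linear map $u$ from $C_A$ to the compact operators on $\h$ such that
$$
\|u\|_k\le\rho_k\quad\text{for all}\quad k\ge1,
$$
and $u$ has no bounded linear extension from $C(\T)$ to $\B(\h)$.
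\end{thm}

We can also replace $\B(\h)$ with an arbitrary von Neumann algebra.

\begin{thm}\label{vna}
For a von Neumann algebra $\M$, the following are equivalent:

{\rm(i)} every bounded linear map from $C_A$ to $\M$ extends to a bounded linear map from $C(\T)$ to $\M$;

{\rm(ii)} $\M$ is a finite direct sum of algebras $M_j\otimes\mathcal Z_j$, where the $\mathcal Z_j$ are commutative von Neumann algebras.
\end{thm}

The last result is a dual form of Theorem \ref{main}. It concerns integral projective tensor products (cf.\ \cite{Pe}). We say that an analytic $\bS_1$-valued function $\Phi$ on the unit disc belongs to $H^\infty\hat\otimes_{\rm i}\bS_1$ if
\begin{equation}\label{ipt}
\Phi(z)=\int g_x(z)T_x\,d\sigma(x),\qquad
\int\|g_x\|_{H^\infty}\|T_x\|_{\bS_1}\,d\sigma(x)<\infty,
\end{equation}
where $\sigma$ is a positive measure, $g_x\in H^\infty$, $T_x\in\bS_1$, and both $g_x(z)$ and $T_x$ are measurable in $x$.

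\begin{thm}\label{ten}
There is a function in the projective tensor product $C(\T)\hat\otimes\bS_1$ whose negative Fourier coefficients vanish and whose analytic extension to the disc does not belong to $H^\infty\hat\otimes_{\rm i}\bS_1$.
\end{thm}

{\bf Proof of Theorem \ref{main}.} For $q\ge6$, let $N_q$ be the number $N$ in \eqref{par}. Choose $k_q$ such that $\rho_k\ge N_q$ for all $k>k_q$. Let $u_q:C_A\to M_{n_q}$ be the map given by Theorem \ref{fin} with $k=k_q$. Then $\|u_q\|_k\le1$ for $k\le k_q$ and $\|u_q\|_k\le N_q$ for $k>k_q$. Thus $\|u_q\|_k\le\rho_k$ for all $k$.

Identify $\h$ with $\bigoplus_{q\ge6}\C^{n_q}$ and put
$$
u(f)=\bigoplus_{q\ge6}\frac1q\,u_q(f).
$$
Then $\|u\|_k=\sup_qq^{-1}\|u_q\|_k\le\rho_k$. Since $\|u_q\|\le1$, the partial sums converge to $u$ in norm. So $u$ is compact and its values are compact operators.

Suppose that $\tilde u$ is a bounded extension of $u$. The compression of $q\tilde u$ to $\C^{n_q}$ is an extension of $u_q$. Hence
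$$
\|\tilde u\|\ge\frac1{68q}\Big(\frac{2^q}{6q}\Big)^q\quad\text{for all}\quad q\ge6,
$$
which is impossible. $\blacksquare$

\medskip

{\bf Proof of Theorem \ref{vna}.} A commutative von Neumann algebra is an injective Banach space. If (ii) holds, we can therefore extend each of the finitely many matrix entries separately.

Suppose that (i) holds. By the open mapping theorem, there is a constant $C$ such that every $u:C_A\to\M$ has an extension of norm at most $C\|u\|$. If (ii) fails, then by the type decomposition, $\M$ contains $n$ pairwise orthogonal equivalent nonzero projections for every $n$. So it contains a $*$-subalgebra isomorphic to $M_n$. By the Arveson--Wittstock theorem, this subalgebra is the range of a contractive projection on $\M$. Hence $\lambda(n,1)\le C$ for all $n$, which contradicts Theorem \ref{asy}. $\blacksquare$

\medskip

{\bf Proof of Theorem \ref{ten}.} Let $Z$ be the closed subspace of $C(\T)\hat\otimes\bS_1$ formed by the functions whose negative Fourier coefficients vanish. Take $u$ from Theorem \ref{main}. For a polynomial $\Phi\in Z$, put
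$$
L(\Phi)=\sum_{j\ge0}\tr\big(u(z^j)\hat\Phi(j)\big).
$$
Let $K_l$ be the Fej\'er kernels. The functionals $L_l(\Phi)=L(K_l*\Phi)$ are continuous on $Z$. If $\Phi$ has a representation \eqref{ipt}, then
$$
|L_l(\Phi)|=\Big|\int\tr\big(u(K_l*g_x)T_x\big)\,d\sigma(x)\Big|
\le\|u\|\int\|g_x\|_{H^\infty}\|T_x\|_{\bS_1}\,d\sigma(x).
$$

Suppose that every $\Phi\in Z$ has such a representation. Then $\sup_l\|L_l\|<\infty$ by the Banach--Steinhaus theorem. Since $L_l(\Phi)\to L(\Phi)$ for polynomials $\Phi$, the functional $L$ is bounded in the norm of $C(\T)\hat\otimes\bS_1$. By the Hahn--Banach theorem, it extends to that whole space.

The dual of $C(\T)\hat\otimes\bS_1$ is the space of bounded linear maps from $C(\T)$ to $\B(\h)$. We thus obtain such a map that agrees with $u$ on $z^j$ for all $j\ge0$. This contradicts Theorem \ref{main}. $\blacksquare$

\medskip

{\bf Remark.} Two questions are not settled here. We do not know whether $\lambda(n,1)$ has the exact order $\log n$. Nor do we know whether a map without a bounded extension can be multiplicative, that is, the functional calculus of a polynomially bounded operator.

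Operators of the form used in \cite{Pi1} cannot give such an example. Let $S$ be a unilateral shift of any multiplicity, let $\Gamma$ be a bounded operator with $S^*\Gamma=\Gamma S$, and let
$$
T=\begin{pmatrix}S^*&\Gamma\\0&S\end{pmatrix},\qquad\text{so that}\qquad
f(T)=\begin{pmatrix}f(S^*)&\Gamma f'(S)\\0&f(S)\end{pmatrix}.
$$
Suppose that $\|\Gamma f'(S)\|\le C\|f\|_{L^\infty}$ for all polynomials $f$, and hence for all entire $f$. The diagonal entries are completely contractive maps on $C_A$, so they extend to $C(\T)$.

Let $g$ be a real trigonometric polynomial with $|g|\le1$, and put $b=2\mathbb P_+g-\hat g(0)$, where $\mathbb P_+$ is the Riesz projection. Then $\operatorname{Re}b=g$ on $\T$ and $b'=(e^b)'e^{-b}$. Hence $\|\Gamma b'(S)\|\le Ce^2$. Thus $g\mapsto\Gamma(\mathbb P_+g)'(S)$ is a bounded extension of the remaining entry. For the particular operators constructed in \cite{Pi1}, this also follows from the $BMO$ estimate proved there.

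\end{document}
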